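\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{challenge}[theorem]{Challenge}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\lcs}{\mathsf{lcs}}
\newcommand{\LCS}{\textsf{LCS}}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\Learn}{\mathsf{Learn}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\best}{\mathsf{best}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\tot}{\mathsf{sum}}
\newcommand{\bx}{\mathsf{box}}
\newcommand{\area}{\mathsf{area}}
\newcommand{\miss}{\mathsf{miss}}
\newcommand{\loss}{\mathsf{loss}}
\newcommand{\Desc}{\mathsf{Desc}}
\newcommand{\E}{\mathbf{E}}

\title{An Approximation Scheme for LCS in Truly Subquadratic Time}
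\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How well the longest common subsequence (\LCS) of two strings of length $n$ can be approximated in truly subquadratic time is a long-standing question. When the optimum is $\lambda n$, Rubinstein, Seddighin, Song and Sun obtained the factor $\Omega(\lambda^3)$. Later work reduced the loss to $n^{o(1)}$, but on general inputs a constant factor was known only in time $n^{2-o(1)}$. For all fixed $\eps,\eta>0$ and over any alphabet, we give the following randomized algorithms.
\begin{itemize}
\item A $(1-\eps)$-approximation for \LCS\ on all inputs in time $O(n^{2-\delta})$, where $\delta=\eps^{O(1)}$.
\item A $(1-\eps)$-approximation for \LCS\ in time $O(n^{1+\eta})$ whenever $\lambda\ge n^{-\delta'}$, where $\delta'>0$ depends only on $\eps$ and $\eta$.
\end{itemize}
Both algorithms output a common subsequence. The main tool is a cascade of online learners of increasing precision, in which each learner only has to recover the rounding error of the previous one.
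\end{abstract}

\section{Introduction}

We study the longest common subsequence problem (\LCS): given strings $A$ and $B$ of length $n$, find a longest string that can be obtained from each of them by deleting characters. Dynamic programming solves the problem in time $O(n^2)$. Under the strong exponential time hypothesis, no exact algorithm is \emph{truly subquadratic}, that is, runs in time $O(n^{2-\delta})$ for a constant $\delta>0$ \cite{abw15,bk15}.

For the companion problem of edit distance, approximation overcomes this barrier. Chakraborty, Das, Goldenberg, Kouck\'y and Saks \cite{cdgks18} obtained a constant factor in truly subquadratic time, and a recent preprint of OpenAI \cite{oai26} obtains the factor $1+\eps$ in time $n^{1+o(1)}$ for every fixed $\eps$. Such results do not settle \LCS. Write $\lambda n$ for the length of the \LCS. Even a $(1+\eps)$-approximation of the insertion--deletion distance $2(1-\lambda)n$ determines $\lambda$ only up to an additive $\eps$. This is enough for constant $\lambda$, but it says nothing when $\lambda$ is, for example, $n^{-0.001}$.

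Multiplicative approximation of \LCS\ has advanced more slowly. In near-linear time, the sampling bound $\sqrt n$ on the loss was improved to $n^{0.498}$ \cite{hsss19} and then to $n^{0.4}$ \cite{bcd21}. Rubinstein, Seddighin, Song and Sun \cite{rsss21} achieved the factor $\Omega(\lambda^3)$ in time $\widetilde O(n^{39/20})$, and the factor $(1-\eps)\lambda^2$ in truly subquadratic time for constant $\lambda$. Nosatzki \cite{nos21}, building on Andoni, Nosatzki, Sinha and Stein \cite{anss22}, reduced the loss to $n^{o(1)}$ in linear time, and reported finding no significant improvement even with time $n^{1.99}$. Mao and Rubinstein \cite{mr26} reached the factor $1-\eps$ in time $n^2/2^{\log^{\Omega(1)}n}$, which is still $n^{2-o(1)}$. For binary strings, a factor slightly above $1/2$ is available in time close to linear \cite{rs20,hl23}. To our knowledge, no truly subquadratic algorithm with any constant factor was known for general alphabets.

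\subsection{Our Results}

We remove the dependence on $\lambda$ from the approximation factor in the main theorem of \cite{rsss21}, and bring the factor arbitrarily close to one.

\begin{theorem}[Main Theorem, formally stated as Theorem~\ref{thm:main}]
For every fixed $\eps\in(0,1/2)$, a randomized algorithm finds a $(1-\eps)$-approximate \LCS\ of any two strings of length $n$ in time $O(n^{2-\delta})$, where $\delta=\eps^{O(1)}$.
\end{theorem}

This turns the subpolynomial saving of \cite{mr26} into a polynomial one. Randomness appears hard to avoid, since a deterministic algorithm with this guarantee would imply new circuit lower bounds \cite{ar18}.

Short solutions can be found exactly in time $\widetilde O(n+\lambda n^2)$. The difficulty therefore lies in long solutions, and for these our running time is close to linear.

\begin{theorem}[Long solutions, formally stated as Theorem~\ref{thm:long}]
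For all fixed $\eps,\eta>0$ there is $\delta>0$ such that a $(1-\eps)$-approximate \LCS\ can be found in time $O(n^{1+\eta})$ whenever $\lambda\ge n^{-\delta}$.
\end{theorem}

The results are asymptotic, and we do not optimize constants. In particular, the exponent $2-\delta$ of the main theorem is much closer to $2$ than the exponent $39/20$ of \cite{rsss21}. We leave open whether it can be made independent of $\eps$. We do not consider longest increasing subsequence, the other problem studied in \cite{rsss21}.

\subsection{Preliminaries}\label{sec:prelim}

We use a word RAM in which a character fits in a word and uniformly random integers are available. Strings of unequal length can be padded with a fresh character. Logarithms are binary, and $x_+=\max\{x,0\}$. We write $L=\lcs(A,B)=\lambda n$.

\paragraph{Chains and boxes.}
A \emph{match} is a pair $(x,y)\in[n]^2$ with $A_x=B_y$. A \emph{chain} is a sequence of matches that strictly increases in both coordinates, so $L$ is the length of a longest chain. A \emph{box} is a set $R=[a,b)\times[a',b')$ with dyadic rational \emph{sides} $a,b,a',b'$. Its \emph{extents} are $b-a$ and $b'-a'$. One box \emph{precedes} another if each of its points is smaller, in both coordinates, than each point of the other.

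For an integer $s\ge2$, the \emph{$s$-grid} of a nonempty box $R$ is defined on each axis separately. On an axis where $R$ has extent $w$, it consists of all multiples of the \emph{spacing} $g=2^{\lfloor\log w\rfloor-s}$. Thus $2^{-s-1}w<g\le2^{-s}w$. For a box $S$, let $[S]_{R,s}$ be the result of rounding every side of $S$ inward to the $s$-grid of $R$. We abbreviate $[R]_s=[R]_{R,s}$; this box is nonempty.

\paragraph{Parameters.}
Fix $\eps\in(0,1/2)$ and $\gamma\in(0,1/4]$ with $1/\gamma$ an integer. Put $\theta=\gamma/20$. Let $D$ be the least multiple of $1/\theta$ that is at least $(C_0/\theta)\log(1/(\eps\theta))$, where $C_0$ is a large absolute constant. Set
\[
M=2^D,\qquad \sigma=M^{-\theta},\qquad \rho=M^{-\theta/2},\qquad T_i=2^iD\quad(i\ge0).
\]
Let $i^*$ be the least $i$ with $T_i\ge\frac18\log\log n$. We assume that $n$ is large in terms of $\eps$ and $\gamma$, since smaller inputs can be solved exactly. In particular $T_{i^*}\le\frac14\log\log n$.

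In Sections~\ref{sec:step1}--\ref{sec:step2}, $O(\cdot)$ hides only absolute constants, and $o(\cdot)$ refers to $n\to\infty$ with $\eps,\gamma$ fixed. Let $c$ be an absolute constant exceeding all the hidden ones. For large enough $C_0$,
\begin{equation}\label{eq:param}
\rho\le\frac{\eps\gamma}{1000}\qquad\text{and}\qquad cT^72^{-\theta T}\le2^{-\theta T/2}\le\rho\quad\text{for all }T\ge D.
\end{equation}
Finally, let $n_0$ be the least power of two above $n$, let $R_0=[0,n_0)^2$, and put $h_0=\lceil\log_Mn_0\rceil$ and $J=\lceil\gamma\log n\rceil$.

\subsection{Techniques Overview}

This subsection is informal, and the proofs do not depend on it.

\subsubsection{Summary of Previous Techniques}

The algorithms of \cite{cdgks18,rsss21} cut the strings into windows and avoid comparing most pairs of windows. They infer the values of many pairs from the triangle inequality or from its ``birthday'' analogue. This inference is the main source of their loss.

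Mao and Rubinstein \cite{mr26} avoid such inferences. They show that an optimal alignment is nearly straight at most scales, and that straight alignments are few enough to be evaluated by sampling. We use this idea too.

The closest algorithm to ours is the edit distance scheme of \cite{oai26}. It refines recursive estimates over a sequence of rounds, makes many recursive calls to earlier rounds but few to the current one, chooses these few by sampling and online learning, and sums the regret over a comparison tree. Our algorithm shares that outline. Our learning rule is a form of Clarkson's iterative reweighting \cite{cla95}. The benefit of trying several actions in each round of an online problem was shown by Bhaskara et al.\ \cite{bgikm23}. None of the theorems of these papers is used below.

\subsubsection{\LCS}

The algorithm is a recursive procedure $\Solve(R,h,j)$, which looks for a chain of length $M^h$ in the box $R$. The \emph{round} $j$ measures effort: the call takes time about $M^{(1+\gamma)h}4^j$. A call can afford to examine all sub-boxes at earlier rounds, but only a few \emph{plans}, meaning small sets of sub-boxes, at the current round. It uses the earlier rounds to learn which plans to try. We can afford $\gamma\log n$ rounds, and the recursion has fewer than $\log n$ levels. So it suffices that each level loses a total of at most about $\eps\gamma L$, \emph{summed over all rounds}.

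When $\lambda=n^{-\delta}$, an entropy argument shows that an optimal chain is straight at a typical scale, but only up to a constant error that depends on $\delta$. This leads us to a constant branching factor $M$, whereas in \cite{mr26,oai26} it grows with $n$. A conflict arises. If sub-boxes are specified to constant precision, each level may lose a constant fraction of the solution in every round. If they are specified to precision $1/\mathrm{polylog}\,n$, the number of plans grows with $n$, and so does the bound on the regret.

\begin{challenge}
Can boxes be learned to unbounded precision with only a small constant regret per level?
\end{challenge}

We do this with a cascade of learners. Learner $i$ jumps $2^i$ levels at once and has rounding error about $2^{-16T_i}$. The logarithm of its number of plans is about $2^{2T_i}$. However, each of its mistakes costs only the rounding error of learner $i-1$, which is about $2^{-8T_i}$. The resulting regrets decay rapidly with $i$. The proof has three steps.

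\paragraph{Step 0 (tree-compatible solutions):} We arrange most of an optimal chain in a tree of pieces that are straight and that lose little when their boxes are rounded. The tree skips irregular scales, at an average price of roughly $\log(1/\lambda)$ rounds times a constant.

\paragraph{Step 1 (sparsification via reweighting):} We give the algorithm, and bound its running time and the regret of each learner on a fixed box.

\paragraph{Step 2 (combining the learners):} Different roundings of the same box are handled by different learners, which may fail in different rounds. We show that only $O(T_i^4)$ roundings matter to learner $i$, and analyze the cascade by induction on $i$.

\section{Organization of the Paper}

Section~\ref{sec:step1} (Step 1) contains the whole algorithm. Sections~\ref{sec:step0} (Step 0) and~\ref{sec:step2} (Step 2) analyze its accuracy, and Appendix~\ref{sec:tools} collects standard tools. Here we derive the two theorems from the lemmas of those sections.

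\begin{theorem}\label{thm:long}
For all fixed $\eps,\eta\in(0,1/2)$ there are $\delta=(\eps\eta)^{O(1/\eta)}$ and a randomized algorithm with the following property. Given strings $A,B$ of length $n$, it runs in time $O(n^{1+\eta})$ and outputs a common subsequence. If $\lcs(A,B)\ge n^{1-\delta}$, the output has length at least $(1-\eps)\lcs(A,B)$ with probability at least $1-n^{-3}$.
\end{theorem}

\begin{proof}
Take $\gamma=1/\lceil4/\eta\rceil$ and $\delta=\eps\gamma/(720M^{130})$, which is $(\eps\eta)^{O(1/\eta)}$. Run $\Solve(R_0,h_0,J)$ independently $\lceil3\log n\rceil$ times, and output the longest chain found.

\textbf{Approximation factor:} Suppose that $\log(1/\lambda)\le\delta\log n$. By Lemma~\ref{lem:accuracy}, one run returns a chain of expected length at least
\[
\Bigl(1-\frac\eps4-\frac{180M^{130}\log(1/\lambda)}{J}\Bigr)L\ \ge\ \Bigl(1-\frac\eps2\Bigr)L.
\]
No chain is longer than $L$. By Markov's inequality, each run therefore reaches $(1-\eps)L$ with probability at least $1/2$.

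\textbf{Runtime:} By Lemma~\ref{lem:time}, one run takes time $n^{o(1)}M^{(1+\gamma)h_0}4^J=n^{1+3\gamma+o(1)}$, and $3\gamma<\eta$.
\end{proof}

\begin{theorem}\label{thm:main}
For every fixed $\eps\in(0,1/2)$ there are $\delta=\eps^{O(1)}$ and a randomized algorithm with the following property. Given any strings $A,B$ of length $n$, it runs in time $O(n^{2-\delta})$ and outputs a common subsequence. With probability at least $1-n^{-3}$, the output has length at least $(1-\eps)\lcs(A,B)$.
\end{theorem}

\begin{proof}
Let $\delta'=\eps^{O(1)}$ be given by Theorem~\ref{thm:long} with $\eta=1/3$. Run that algorithm, run the algorithm of Fact~\ref{fact:short} with $q=\lceil n^{1-\delta'}\rceil$, and output the longer answer. If $L\le q$, the second answer is optimal. Otherwise Theorem~\ref{thm:long} applies. The total time is $\widetilde O(n^{4/3}+n^{2-\delta'})$, so we may take $\delta=\delta'/2$.
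\end{proof}

\section{\LCS\ Step 1: Sparsification via Reweighting}\label{sec:step1}

\subsection{The algorithm}

A \emph{task} is a pair $(R,h)$ of a nonempty box and an integer \emph{height} $h\ge0$. Its \emph{capacity} is $M^h$. The procedure $\Solve(R,h,j)$ returns a chain in $R$ of length at most $M^h$.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
$\Solve(R,h,j)$
\begin{enumerate}
\item If $j<0$ or $R$ is empty, return the empty chain.
\item If $h=0$, write $R=[a,b)\times[a',b')$. Return the point $(\lceil a\rceil,\lceil a'\rceil)$ if it is a match in $R$, and the empty chain otherwise.
\item Return the longest among $\Solve(R,h,j-1)$ and the chains $\Learn_i([R]_{50T_i},h,j)$ for all $0\le i\le i^*$ with $2^i\le h$.
\end{enumerate}
\end{minipage}}
\end{center}

All calls to $\Solve$ and $\Learn_i$ are memoized. Each tuple $(i,R,h,j)$ has its own independent coins, which $\Learn_i(R,h,j)$ uses. The answer to every possible call is thus a well-defined random variable, whether or not the call is made. The length $|\Solve(R,h,j)|$ is nondecreasing in $j$.

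To define $\Learn_i(R,h,j)$, fix $i,R,h$ and put
\[
T=T_i,\qquad \mu=M^h,\qquad \Delta=180T,\qquad K=2^{\theta T}.
\]
For $s\ge60$, let $\Sub_s$ be the set of tasks $(S,h')$ such that $h-s\le h'<h$, $S\subseteq R$, and every side of $S$ is a side of $R$ or lies on the $s$-grid of $R$. Each axis offers at most $2^{s+1}+2$ coordinates, so $|\Sub_s|\le2^{5s}$.

\begin{definition}[diagonal]\label{def:diagonal}
Let $R=[a,b)\times[a',b')$ and $w=b-a$, and let $g$ be the spacing of the $s$-grid of $R$ on the first axis. Choose multiples $\alpha<\beta$ of $g$ in $[a-3w,b+3w]$. Put $z_m=\alpha+m(\beta-\alpha)/M$ and
\[
I_m=\bigl[\,g\lceil z_{m-1}/g\rceil+g,\ g\lfloor z_m/g\rfloor-g\,\bigr)\qquad(1\le m\le M).
\]
Make a similar choice on the second axis to obtain intervals $I'_m$. The set of tasks $(R\cap(I_m\times I'_m),h-1)$, with empty boxes omitted, is an \emph{$s$-diagonal}. It is \emph{fine} if $s=60D$ and \emph{coarse} if $s=D+3\theta D+3$.
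\end{definition}

\begin{definition}[plan]
For $i=0$, the \emph{plans} are the fine diagonals, the coarse diagonals and the empty set. For $i\ge1$, a plan is any subset of $\Sub_{60T}$ whose heights lie in $[h-2^{i+1},h-2^i]$ and whose capacities sum to at most $\mu$.
\end{definition}

Every plan is a subset of $\Sub_{60T}$, and for $i\ge1$ it has at most $2^{2T}$ tasks. So the number $N$ of plans satisfies
\begin{equation}\label{eq:plans}
\log N=O(D)\quad\text{for }i=0,\qquad\qquad \log N=O(T2^{2T})\quad\text{for }i\ge1.
\end{equation}
The \emph{pool} is the union of all coarse diagonals, and $\Pi$ is its size. On each axis, a box of the pool has $O(M^{1+3\theta})$ possible lower sides and spans $O(M^{3\theta})$ grid spacings. Hence $\Pi=O(M^{2+12\theta})$.

\paragraph{The value of a plan.}
For a plan $\pi$ and an integer $j$, consider two kinds of answers:
\begin{itemize}
\item the \emph{stale} answers $\Solve(S,h',j-3s)$, for all integers $60T\le s\le j/3$ and all $(S,h')\in\Sub_s$;
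\item the \emph{fresh} answers $\Solve(S,h',j)$, for all $(S,h')\in\pi$.
\end{itemize}
View each answer as its box $S$, weighted by the length of the answer. Take a heaviest sequence of these boxes in which each precedes the next, concatenate the corresponding answers, and truncate the result to length at most $\mu$. This is a chain in $R$. Let $\val_j(\pi)$ be its length, which is $0$ for $j<0$. Put
\[
\best_j=\max_\pi\val_j(\pi),\qquad \gap_j=\best_j-\best_{j-\Delta}.
\]
Each $\val_j(\pi)$ is nondecreasing in $j$. Every fresh answer of round $j-\Delta\ge0$ is a stale answer of round $j$, with $s=60T$. Therefore
\begin{equation}\label{eq:sandwich}
\best_{j-\Delta}\le\val_j(\emptyset)\le\val_j(\pi)\le\best_j\le\mu\qquad\text{for every plan }\pi.
\end{equation}
In particular, the gaps in one residue class modulo $\Delta$ are nonnegative and sum to at most $\mu$.

\paragraph{Weights.}
For $1\le q\le16T$, a round $j\ge0$ belongs to the \emph{class} $(j\bmod\Delta,\,q)$ if $2^{-q}\mu<\gap_j\le2^{1-q}\mu$. Rounds with $\gap_j\le2^{-16T}\mu$ belong to no class. A class with second index $q$ has at most $2^q$ rounds.

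Each class has its own weights on the plans. They start at $1$ and are updated after each round $j$ of the class, in increasing order of $j$. Let $\tau_j$ be the largest number such that the plans with $\val_j(\pi)\ge\tau_j$ carry at least a $1/K$ fraction of the current weight. The update doubles the weight of each plan with $\val_j(\pi)>\tau_j$. By the maximality of $\tau_j$, these plans carry less than a $1/K$ fraction of the weight before the update.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
$\Learn_i(R,h,j)$
\begin{enumerate}
\item Request all stale answers of round $j$. Compute $\val_{j'}(\pi)$ for all plans $\pi$ and all $0\le j'\le j-\Delta$.
\item For each $1\le q\le16T$, compute the weights of the class $(j\bmod\Delta,\,q)$ after all its rounds before $j$. Choose $K^2$ plans independently, with probabilities proportional to these weights.
\item If $i=0$, draw $\lceil\Pi M^{3\theta-1}\rceil$ independent uniform tasks from the pool and solve them at round $j$. Choose, in addition, a coarse diagonal that maximizes the total length of the answers to the draws it contains, counted with multiplicity.
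\item Request the fresh answers of every chosen plan. Return the chain of a chosen plan with the largest $\val_j$.
\end{enumerate}
\end{minipage}}
\end{center}

Line 1 needs no further recursion. Solving a task of positive height also solves it at all earlier rounds, and at height $0$ the answer is the same in all rounds $j\ge0$.

\subsection{Running time}

\begin{lemma}\label{lem:time}
$\Solve(R_0,h_0,J)$ always terminates in time $n^{o(1)}M^{(1+\gamma)h_0}4^J$.
\end{lemma}

\begin{proof}
Give a call $\Solve(R,h,j)$ with $j\ge0$ the budget $W=M^{(1+\gamma)h}4^j\ge1$. Consider the calls to $\Solve$ that it makes, either itself or through its learners. As fractions of $W$, their budgets are as follows.
\begin{itemize}
\item The call to round $j-1$ contributes $1/4$.
\item The stale answers of $\Learn_i$ contribute at most $\sum_{s\ge60T_i}2^{5s}4^{-3s}=2^{1-60T_i}$.
\item A plan of $\Learn_i$ has total capacity at most $M^h$ and heights at most $h-2^i$, so it contributes at most $M^{-\gamma2^i}=2^{-20\theta T_i}$. At most $16T_i2^{2\theta T_i}+1$ plans are chosen.
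\item The $O(M^{1+15\theta})$ draws in line 3 contribute $O(M^{-5\theta})$.
\end{itemize}
By \eqref{eq:param}, the sum is at most $1/4+\sum_i2^{-\theta T_i/2}\le1/4+2\rho\le1/2$. So the budgets of all calls in the recursion sum to at most twice the initial budget.

It remains to bound the nonrecursive work of a call by $n^{o(1)}W$. By \eqref{eq:plans} and $T_i\le\frac14\log\log n$, there are $n^{o(1)}$ plans. For each plan and each of at most $J+1$ rounds, we find a heaviest sequence among at most $n^{o(1)}W$ boxes. This takes near-linear time, by sweeping the first axis and keeping prefix maxima over the second. Writing the output takes time $O(M^h)$.

Finally, all numbers have $O(\log n)$ bits. A weight is doubled at most $J$ times. Passing to a sub-box on an $s$-grid adds at most $s$ fractional bits to the sides, and it either lowers the round by $3s$ or lowers the height by at least $s/(60D)$.
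\end{proof}

\subsection{Guarantees of the learners}

We keep $i,R,h$ fixed. Write $\out_j=|\Learn_i(R,h,j)|$, with $\out_j=0$ for $j<0$. By \eqref{eq:sandwich},
\begin{equation}\label{eq:gap}
\out_j\ge\val_j(\emptyset)\qquad\text{and}\qquad\val_j(\pi)-\out_j\le\gap_j\quad\text{for every plan }\pi.
\end{equation}
In both proofs below we condition on the coins of all calls of height less than $h$. This fixes all values, gaps, classes, weights and thresholds, and it leaves the coins of $\Learn_i(R,h,j)$ unaffected.

\begin{lemma}[regret]\label{lem:regret}
For every fixed plan $\pi$ and every $U\ge0$,
\[
\E\sum_{j\ge0}\min\bigl\{U,\ (\val_j(\pi)-\out_j-2^{-16T}\mu)_+\bigr\}\ \le\ O(T^2)\,\bigl(U\log N+2^{-\theta T}\mu\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:gap}, rounds in no class contribute nothing. Fix a class with second index $q$. Each of its at most $2^q$ rounds contributes at most $\min\{U,2^{1-q}\mu\}$.

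Each update multiplies the total weight by at most $1+1/K$, so the final total weight is at most $N(1+1/K)^{2^q}$. Hence the weight of $\pi$ is doubled in at most $\log N+2^{q+1}/K$ rounds. These rounds contribute at most $U\log N+4\mu/K$.

In every other round $j$ of the class, $\val_j(\pi)\le\tau_j$. Line 2 makes $K^2$ draws from the weights of this class, and each has value at least $\tau_j$ with probability at least $1/K$. So $\out_j<\val_j(\pi)$ with probability at most $(1-1/K)^{K^2}\le1/K$. These rounds contribute at most $2\mu/K$ in expectation.

Summing over the $16T\Delta=O(T^2)$ classes gives the lemma.
\end{proof}

For a diagonal $\pi$, let $\tot_j(\pi)$ be the total length of its fresh answers at round $j$. Its boxes precede one another in order and its capacities sum to at most $\mu$, so $\tot_j(\pi)\le\val_j(\pi)$.

\begin{lemma}[sampling]\label{lem:sampling}
Let $i=0$. For every fixed coarse diagonal $\pi$,
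\[
\E\sum_{j\ge0}(\tot_j(\pi)-\out_j-2\sigma\mu)_+\le\sigma\Delta\mu.
\]
\end{lemma}

\begin{proof}
We may assume that $\Pi>0$. Fix $j$, let $Z$ be the number of draws in line 3, and put $m=ZM/\Pi\ge M^{3\theta}$. For a coarse diagonal $\pi'$, let $Y(\pi')$ be its score in line 3 divided by $M^{h-1}$. This is a sum of independent variables in $[0,1]$ with mean $m\cdot\tot_j(\pi')/\mu\le m$. By Fact~\ref{fact:chernoff}, \eqref{eq:plans} and \eqref{eq:param}, the probability that some $Y(\pi')$ deviates from its mean by more than $\sigma m$ is at most $2^{O(D)}\exp(-M^\theta/3)\le\sigma$.

If no such deviation occurs, the chosen diagonal $\pi'$ satisfies $\out_j\ge\tot_j(\pi')\ge\tot_j(\pi)-2\sigma\mu$, and round $j$ contributes nothing. Otherwise it contributes at most $\gap_j$, by \eqref{eq:gap}. The lemma follows from $\sum_j\gap_j\le\Delta\mu$.
\end{proof}

\section{\LCS\ Step 0: Tree-compatible Solutions}\label{sec:step0}

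From now on assume $L\ge\sqrt n$, and fix a longest chain $(x_1,y_1),\dots,(x_L,y_L)$. The objects of this section are used only in the analysis. They do not depend on the coins of the algorithm.

\subsection{Good segments}

Extend the chain to all integer indices by $x_{p+L}=x_p+n$ and $y_{p+L}=y_p+n$, and then to real indices by linear interpolation. The \emph{spans} of a real interval $I=[t,t']$ are $w_A(I)=x_{t'}-x_t$ and $w_B(I)=y_{t'}-y_t$. Both are at least $|I|=t'-t$.

A \emph{segment} of height $h$ is an interval $P=[t,t']$ of length $M^h$ with $t\in\mathbb Z+\frac12$. We write $h(P)=h$. The \emph{matches of $P$} are the $|P|$ points $(x_p,y_p)$ with integer $p\in P$. If $h\ge1$, then $P$ splits into $M$ segments of height $h-1$, called its \emph{parts}, and we put $\bx(P)=[x_t,x_{t'})\times[y_t,y_{t'})$. If $h=0$, then $\bx(P)$ is the unit square centered at the match of $P$. Nested segments have nested boxes. If one segment lies to the left of another, its box precedes the other's box.

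\begin{definition}[good segment]
A segment $P$ of height $h$ is \emph{good} if $h\ge2^{i^*}$ and the following hold for both $w\in\{w_A,w_B\}$.
\begin{itemize}
\item \emph{Straightness:} every part $P'$ satisfies $|w(P')-w(P)/M|\le M^{-62}w(P)$.
\item \emph{Thin ends:} for $1\le k\le Dh+1$, the prefix and the suffix of $P$ of length $2^{-k}|P|$ each have span at least $2^{-3k}w(P)$.
\end{itemize}
\end{definition}

Let $\beta_h$ be the fraction of segments of height $h$, taken modulo $L$, that are not good.

\begin{lemma}[few segments are not good]\label{lem:entropy}
For every $H$, we have $\sum_{h=0}^H\beta_h\le2^{i^*}+8M^{125}\log(1/\lambda)$.
\end{lemma}

\begin{proof}
For an interval $I$ with halves $I_0,I_1$, define
\[
\kappa(I)=\sum_{w\in\{w_A,w_B\}}\log\frac{w(I)^2}{4\,w(I_0)\,w(I_1)}.
\]
If a half carries a fraction $\alpha$ of $w(I)$, the corresponding summand is $-\log(4\alpha(1-\alpha))\ge(2\alpha-1)^2$. Hence
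\begin{equation}\label{eq:kappa}
|2\alpha-1|\le\sqrt{\kappa(I)}\qquad\text{and}\qquad\alpha\ge2^{-2-\kappa(I)}.
\end{equation}

For an integer $e\ge0$, let $\bar\kappa_e$ be the average of $\kappa([t,t+2^e])$ over $t\in\mathbb Z+\frac12$ modulo $L$. For a fixed $w$, let $m_e$ be the average of $\log(w([t,t+2^e])/2^e)$. The contribution of $w$ to $\bar\kappa_e$ equals $2(m_e-m_{e-1})$ for $e\ge1$. For $e=0$ it is at most $2m_0$, because spans are at least lengths. The average of $w([t,t+2^e])/2^e$ is $n/L$, so $m_e\le\log(1/\lambda)$ by Jensen's inequality. Telescoping gives
\begin{equation}\label{eq:telescope}
\sum_{e\ge0}\bar\kappa_e\le4\log(1/\lambda).
\end{equation}

\emph{Straightness.} The parts of a segment $P$ of height $h\ge1$ arise from $D$ stages of halving, in which $M-1$ intervals are halved. Suppose that all these intervals have $\kappa\le M^{-124}$. By \eqref{eq:kappa}, each part then has span between $(1-M^{-62})^Dw(P)/M$ and $(1+M^{-62})^Dw(P)/M$. Since $2D\le M$, the segment is straight. By Markov's inequality and a union bound, the fraction of segments of height $h$ that are not straight is at most $M^{125}\sum_{D(h-1)<e\le Dh}\bar\kappa_e$.

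\emph{Thin ends.} Fix a left endpoint $t$ and put $\kappa_e=\kappa([t,t+2^e])$. Suppose that the segment of height $h$ starting at $t$ violates the prefix condition for some $k$. Applying \eqref{eq:kappa} $k$ times shows that $\sum_{Dh-k<e\le Dh}\kappa_e>k$. By Fact~\ref{fact:maximal}, at most $\sum_e\kappa_e$ heights $h\le H$ have this property. Now average over $t$, and treat suffixes symmetrically. The fractions of segments without thin ends, summed over the heights, are at most $2\sum_e\bar\kappa_e$.

The heights below $2^{i^*}$ contribute at most $2^{i^*}$. Together with \eqref{eq:telescope}, this proves the lemma.
\end{proof}

\subsection{Construction of the tree}

Let $H$ be the largest integer with $M^H\le\eps L/20$. For large $n$ we have $2^{i^*}\le H\le\log n$ and $H<h_0$. Tile the line with segments of height $H$ at a uniformly random offset, and keep those contained in $[\frac32,L-\frac12]$. They contain
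\[
L'\ge L-2M^H\ge(1-\eps/10)L
\]
matches. Split the kept segments into parts recursively, down to height $0$, and call the resulting family $\mathcal F$. A given segment of height $h$ belongs to $\mathcal F$ with probability at most $M^{-h}$. By Lemma~\ref{lem:entropy}, we can therefore fix an offset for which the total length $\Lambda$ of the members of $\mathcal F$ that are not good satisfies
\begin{equation}\label{eq:bad}
\Lambda\le L\bigl(2^{i^*}+8M^{125}\log(1/\lambda)\bigr).
\end{equation}

The tree has a \emph{root} with box $R_0$ and height $h_0$. Its other nodes are the good members of $\mathcal F$ and the $L'$ members of height $0$, which are the leaves. The parent of a node is the smallest good member of $\mathcal F$ that properly contains it, or the root if there is none. The children of a good node partition it. The edge from $P$ to a child $Q$ has \emph{length}
\[
\Bigl\lceil\log\frac{\area(\bx(P))}{\area(\bx(Q))}\Bigr\rceil+D\,\bigl(h(P)-h(Q)\bigr)\ \ge\ D.
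\]
Along a downward path of total length $\ell$, each extent of the box shrinks by a factor of at most $2^\ell$, and the height drops by at most $\ell/D$.

A good node is \emph{smooth} if all its parts are good. An edge from a smooth node to a child lowers the height by one, and by straightness its length is at most $3D+2\le4D$. All other edges, including those leaving the root, are \emph{rough}. Let $r(Q)$ be the total length of the rough edges between the root and $Q$.

\begin{lemma}[rough edges are short on average]\label{lem:rough}
$\displaystyle\sum_{\text{leaves }Q}r(Q)\le L\bigl(M^{130}\log(1/\lambda)+o(\log n)\bigr)$.
\end{lemma}

\begin{proof}
Drop the ceilings from the edge lengths, which changes each length by a factor of at most $2$. Every path from the root to a leaf then has length $2\log n_0+Dh_0\le3Dh_0$. By the inequality of arithmetic and geometric means, applied on each axis, the $M$ edges leaving a smooth node $P$ have average length at least $3D$. So they contribute at least $3D|P|$ to the sum of the lengths of all root-to-leaf paths.

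The members of $\mathcal F$ of positive height have total length $L'H$. Such a member is smooth unless it, or one of its parts, is not good. So the smooth nodes satisfy $\sum_P|P|\ge L'H-(M+1)\Lambda$. Restoring the ceilings, we get
\[
\sum_{\text{leaves }Q}r(Q)\le6D\bigl(L'(h_0-H)+(M+1)\Lambda\bigr).
\]
Now use $D(h_0-H)\le\log(1/\lambda)+\log(40M^2/\eps)$, the bound \eqref{eq:bad}, and $2^{i^*}\le\log\log n$.
\end{proof}

\subsection{Admissible boxes}

The algorithm encounters rounded versions of the boxes of the tree. We now describe them. For a non-root node $Q$ and a box $R$, let $\miss_Q(R)$ be the number of matches of $Q$ outside $R$.

\begin{lemma}[trimming]\label{lem:trim}
Let $Q$ be a non-root node and let $k\ge1$ be an integer. Suppose that $S$ arises from $\bx(Q)$ by moving each side inward by less than $2^{-3k}$ times the extent on its axis. Then $\miss_Q(S)\le2\cdot2^{-k}|Q|$.
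\end{lemma}

\begin{proof}
A leaf keeps its match, which lies at the center of its box. Let $Q$ be good of height $h$, and put $k'=\min\{k,Dh+1\}$. By thin ends, the index of a lost match lies in the interior of the prefix or the suffix of length $2^{-k'}|Q|$. Each of these interiors contains $2^{-k}|Q|$ integers if $k\le Dh$, and none otherwise.
\end{proof}

\begin{definition}[admissible box]
Let $Q$ be a non-root node. A nonempty box $R\subseteq\bx(Q)$ is \emph{admissible} for $Q$ if each side $z$ of $R$ has a \emph{witness}: a number $g=2^e$ with $e\in\mathbb Z$ such that $z$ is a multiple of $g$ and lies within $3g$ of the corresponding side of $\bx(Q)$.
\end{definition}

In particular, $\bx(Q)$ is admissible for $Q$. For a good node $P$, let $V_i(P)$ be the set of boxes $R'=[R]_{50T_i}$ such that $R$ is admissible for $P$ and $\miss_P(R')<|P|/4$.

\begin{lemma}\label{lem:admissible}
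The following hold.
\begin{enumerate}
\item[(a)] If an admissible box is rounded inward to a grid whose spacings are powers of two, the result is empty or admissible.
\item[(b)] If $R$ is admissible for $P$ and $S$ is admissible for a descendant $Q$ of $P$, then $R\cap S$ is empty or admissible for $Q$.
\item[(c)] If $R$ is admissible for a good node $P$, then $\miss_P([R]_{50T_i})\le\miss_P(R)+2\cdot2^{-16T_i}|P|$.
\item[(d)] Each extent of a box in $V_i(P)$ is at least a third of that of $\bx(P)$, and $|V_i(P)|=O(T_i^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let a side have witness $g$, and let the spacing be $g'$. If $g'\le g$, the side does not move. Otherwise $g\le g'/2$, and the side ends at distance less than $3g+g'\le3g'$ from the side of the node's box. Then $g'$ is a witness.

(b) Each side of $R\cap S$ is a side of $S$ or of $R$. In the second case it is no farther from the corresponding side of $\bx(Q)$ than from that of $\bx(P)$, because $R\cap S\subseteq\bx(Q)\subseteq\bx(P)$. In both cases it keeps its witness.

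(c) Let $w$ be the extent of $\bx(P)$ on some axis. By the proof of (a), a side that moves ends within $3\cdot2^{-50T_i}w<2^{-48T_i}w$ of the side of $\bx(P)$. Lemma~\ref{lem:trim} with $k=16T_i$ bounds the number of newly lost matches.

(d) A box $R'=[R]_{50T_i}\in V_i(P)$ contains a match from the first quarter of $P$ and one from the last quarter. By straightness, the middle half of $P$ has span at least $w/3$. So $R'$, and hence $R$, has extent at least $w/3$.

Each side of $R'$ is thus a multiple of a power of two exceeding $2^{-50T_i}w/6$. A smaller witness can be replaced by this power. The side also lies within $w$ of the side of $\bx(P)$, so a witness larger than $w$ can be replaced by the least power of two that is at least $w$. This leaves $O(T_i)$ possible witnesses, and each allows at most four positions for the side.
\end{proof}

\section{\LCS\ Step 2: Combining the Learners}\label{sec:step2}

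Give each node $Q$ the \emph{delay} $d(Q)=180\,r(Q)$. For a non-root node $Q$ and $j\ge0$, define the \emph{deficit}
\[
F_j(Q)=\max_{R\text{ admissible for }Q}\Bigl(|Q|-\bigl|\Solve(R,h(Q),j-d(Q))\bigr|-4\,\miss_Q(R)\Bigr)_+ .
\]
The factor $4$ makes boxes that miss a quarter of the matches irrelevant. For a leaf $Q$, line 2 of $\Solve$ finds the match in every admissible box that contains it. So $F_j(Q)=0$ for $j\ge d(Q)$, and
\begin{equation}\label{eq:leaf}
\sum_{j\ge0}F_j(Q)\le d(Q)\qquad\text{for every leaf }Q.
\end{equation}

For a non-root node $P$, let $\Desc_i(P)$ be the set of nodes reached from $P$ by descending $2^i$ edges, stopping early at leaves. These nodes partition $P$. Define
\[
\loss^i_j(P)=\Bigl(F_j(P)-\sum_{Q\in\Desc_i(P)}F_j(Q)\Bigr)_+ ,
\]
which is $0$ for a leaf. For $i\ge1$, the set $\Desc_i(P)$ is the disjoint union of the sets $\Desc_{i-1}(Q)$ over $Q\in\Desc_{i-1}(P)$. Therefore
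\begin{equation}\label{eq:compose}
\loss^i_j(P)\le\loss^{i-1}_j(P)+\sum_{Q\in\Desc_{i-1}(P)}\loss^{i-1}_j(Q).
\end{equation}

\subsection{Plans that follow the tree}

Fix a good node $P$ and $0\le i\le i^*$. Put $T=T_i$ and $u_i=17\cdot2^{-16T_i}$. A superscript $R$ on $\val$, $\out$ or $\tot$ refers to $\Learn_i(R,h(P),\cdot)$, for which $\mu=|P|$. We abbreviate $j'=j-d(P)$. For $R\in V_i(P)$, define the target
\[
G_j(R)=|P|-4\,\miss_P(R)-\sum_{Q\in\Desc_i(P)}F_j(Q).
\]

\begin{lemma}[reference plans]\label{lem:reference}
For each $R\in V_i(P)$ there is a plan $\pi_R$, independent of $j$ and of the coins, such that
\[
\val^R_{j'}(\pi_R)\ge G_j(R)-8\cdot2^{-16T}|P|\qquad\text{for all }j\ge0.
\]
If $i=0$ and $P$ is not smooth, we can take $\pi_R=\emptyset$. If $i=0$ and $P$ is smooth, there is also a fixed coarse diagonal $\pi'_R$ with $\tot^R_{j'}(\pi'_R)\ge G_j(R)-8\sigma|P|$ for all $j\ge0$.
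\end{lemma}

\begin{proof}
The box $R$ is admissible for $P$ by Lemma~\ref{lem:admissible}(a). Suppose that for each $Q\in\Desc_i(P)$ we have an admissible box $S_Q$ with $\miss_Q(S_Q)\le2\zeta|Q|$. By Lemma~\ref{lem:admissible}(b) and the definition of $F_j(Q)$,
\[
|\Solve(R\cap S_Q,h(Q),j-d(Q))|\ge|Q|-4\,\miss_Q(R)-8\zeta|Q|-F_j(Q).
\]
This also holds when $R\cap S_Q$ is empty, since the right side is then negative. Summing over $Q$ gives
\begin{equation}\label{eq:sum}
\sum_{Q\in\Desc_i(P)}|\Solve(R\cap S_Q,h(Q),j-d(Q))|\ge G_j(R)-8\zeta|P|.
\end{equation}
The boxes $R\cap S_Q$ precede one another in order. The right side of \eqref{eq:sum} is at most $\mu$, so the truncation in the definition of $\val$ does no harm. It remains to choose the $S_Q$ so that the learner has answers at least as long as those in \eqref{eq:sum}.

\medskip\noindent\textbf{Case 1: $i\ge1$, or $P$ is not smooth.}
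Put
\[
r_Q=r(Q)-r(P),\qquad s_Q=60\max\{T,r_Q\},\qquad S_Q=[\bx(Q)]_{R,s_Q}.
\]
The path from $P$ to $Q$ has at most $2^i$ edges, so its length is at most $4T+r_Q\le s_Q-48T$. Each side of $\bx(Q)$ therefore moves by less than $2^{-48T}$ times its extent. By Lemmas~\ref{lem:trim} and~\ref{lem:admissible}(a), inequality \eqref{eq:sum} holds with $\zeta=2^{-16T}$.

Discard the $Q$ for which $R\cap S_Q$ is empty. For every other $Q$, the task $(R\cap S_Q,h(Q))$ belongs to $\Sub_{s_Q}$. If $r_Q\ge T$, then $j'-3s_Q=j-d(Q)$. So the answer in \eqref{eq:sum} is a stale answer of round $j'$, unless its round is negative and it is empty.

Let $\pi_R$ consist of the tasks with $r_Q<T$. Their fresh answers are at least as long as those in \eqref{eq:sum}, because $j'\ge j-d(Q)$. We check that $\pi_R$ is a plan. If $i=0$, every edge from $P$ to a child is rough, so $r_Q\ge D=T$ and $\pi_R$ is empty. If $i\ge1$, the capacities sum to at most $|P|$, and $h(P)-h(Q)\le2^i+r_Q/D\le2^{i+1}$. Also $h(P)-h(Q)\ge2^i$: either the path has $2^i$ edges, or $Q$ is a leaf and $h(P)\ge2^{i^*}$.

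\medskip\noindent\textbf{Case 2: $i=0$ and $P$ is smooth.}
The nodes $Q$ are now the parts of $P$, and $d(Q)=d(P)$. Let $(s,k)$ be either $(60D,16D)$ or $(D+3\theta D+3,\theta D)$. In both cases $D+3k+3\le s\le60D$.

Fix an axis. Let $w$ be the extent of $\bx(P)$ and let $g$ be the spacing of the $s$-grid of $R$. By Lemma~\ref{lem:admissible}(d), $R$ has extent at least $w/3$, so $2^{-s}w/6<g\le2^{-s}w$. Take $\alpha$ and $\beta$ to be the multiples of $g$ nearest to the two sides of $\bx(P)$. The same bound on the extent shows that they lie in the range allowed by Definition~\ref{def:diagonal}.

By straightness, each $z_m$ is within $g/2+M^{-61}w\le g$ of the corresponding boundary of the parts' boxes. So $I_m$ arises from the range of the $m$-th part's box by moving each end inward, by less than $3g$, to a multiple of $g$. That box has extent at least $w/(2M)$, and $3g<2^{-3k}w/(2M)$.

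Do the same on the other axis, and put $S_Q=I_m\times I'_m$ for the $m$-th part $Q$. Then $S_Q$ is admissible for $Q$, and by Lemma~\ref{lem:trim} inequality \eqref{eq:sum} holds with $\zeta=2^{-k}$. Its left side is $\tot^R_{j'}$ of the diagonal just constructed. The two choices of $(s,k)$ give $\pi_R$ and $\pi'_R$.
\end{proof}

\begin{lemma}[from loss to regret]\label{lem:loss}
For every $j\ge0$,
\begin{equation}\label{eq:fine}
\bigl(\loss^i_j(P)-u_i|P|\bigr)_+\le\max_{R\in V_i(P)}\bigl(\val^R_{j'}(\pi_R)-\out^R_{j'}-2^{-16T}|P|\bigr)_+ .
\end{equation}
If $i=0$ and $P$ is smooth, then also
\begin{equation}\label{eq:coarse}
\bigl(\loss^0_j(P)-u_0|P|-10\sigma|P|\bigr)_+\le\max_{R\in V_0(P)}\bigl(\tot^R_{j'}(\pi'_R)-\out^R_{j'}-2\sigma|P|\bigr)_+ .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $F_j(P)>u_i|P|$, as otherwise the left sides vanish. Let $\widehat R$ attain the maximum in $F_j(P)$, and put $R=[\widehat R]_{50T}$. Since $h(P)\ge2^{i^*}$, line 3 of $\Solve$ gives $|\Solve(\widehat R,h(P),j')|\ge\out^R_{j'}$. By Lemma~\ref{lem:admissible}(c),
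\[
F_j(P)\le|P|-\out^R_{j'}-4\,\miss_P(R)+8\cdot2^{-16T}|P|.
\]
Our assumption now forces $\miss_P(R)<|P|/4$, so $R\in V_i(P)$. Subtracting the deficits of the descendants gives
\[
F_j(P)-\sum_{Q\in\Desc_i(P)}F_j(Q)\le G_j(R)-\out^R_{j'}+8\cdot2^{-16T}|P|.
\]
Both inequalities follow by bounding $G_j(R)$ with Lemma~\ref{lem:reference}.
\end{proof}

\subsection{The cascade}

For a non-root node $P$, define the total loss beyond the rounding error,
\[
X_i(P)=\sum_{j\ge0}\bigl(\loss^i_j(P)-u_i|P|\bigr)_+ .
\]

\begin{lemma}[cascade]\label{lem:cascade}
For every non-root node $P$ and every $0\le i\le i^*$, we have $\E X_i(P)\le(2^{i+1}-1)\rho|P|$.
\end{lemma}

\begin{proof}
The claim is trivial for leaves, so let $P$ be good. For every $U\ge0$ and every real $x$, we have $x_+=\min\{U,x_+\}+(x-U)_+$. Apply this identity to each term of $X_i(P)$. To bound the first summand, use \eqref{eq:fine}, replace the maximum by a sum over the $O(T^4)$ boxes of $V_i(P)$, and apply Lemma~\ref{lem:regret} to each box. This gives
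\begin{equation}\label{eq:split}
\E X_i(P)\le O(T^6)\bigl(U\log N+2^{-\theta T}|P|\bigr)+\E\sum_{j\ge0}\bigl(\loss^i_j(P)-u_i|P|-U\bigr)_+ ,
\end{equation}
where $\log N$ is bounded as in \eqref{eq:plans}. We proceed by induction on $i$.

Let $i=0$. If $P$ is not smooth, then $\pi_R=\emptyset$, and $X_0(P)=0$ by \eqref{eq:gap} and \eqref{eq:fine}. If $P$ is smooth, take $U=10\sigma|P|$. The first term of \eqref{eq:split} is $O(D^7)\sigma|P|$. By \eqref{eq:coarse} and Lemma~\ref{lem:sampling}, the second is at most $|V_0(P)|\cdot180D\sigma|P|=O(D^5)\sigma|P|$. Their sum is at most $\rho|P|$ by \eqref{eq:param}.

Let $i\ge1$, and take $U=2u_{i-1}|P|=34\cdot2^{-8T}|P|$. By \eqref{eq:plans} and \eqref{eq:param}, the first term of \eqref{eq:split} is
\[
O(T^6)\bigl(T2^{-6T}+2^{-\theta T}\bigr)|P|\le\rho|P|.
\]
The nodes of $\Desc_{i-1}(P)$ partition $P$, so \eqref{eq:compose} yields
\[
\bigl(\loss^i_j(P)-U\bigr)_+\le\bigl(\loss^{i-1}_j(P)-u_{i-1}|P|\bigr)_++\sum_{Q\in\Desc_{i-1}(P)}\bigl(\loss^{i-1}_j(Q)-u_{i-1}|Q|\bigr)_+ .
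\]
By induction, the second term of \eqref{eq:split} is at most $2(2^i-1)\rho|P|$. Adding the two terms completes the proof.
\end{proof}

\subsection{Guarantee of the algorithm}

\begin{lemma}\label{lem:accuracy}
If $L\ge\sqrt n$, then
\[
\E\,|\Solve(R_0,h_0,J)|\ge\Bigl(1-\frac\eps4-\frac{180M^{130}\log(1/\lambda)}{J}\Bigr)L.
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of children of the root. Starting from $\mathcal C$, repeatedly replace every node $P$ by $\Desc_{i^*}(P)$. The nodes of each stage have total length $L'\le L$, and only leaves remain after $\lceil H/2^{i^*}\rceil\le2H/2^{i^*}$ stages. At each stage we use
\[
F_j(P)\le\sum_{Q\in\Desc_{i^*}(P)}F_j(Q)+u_{i^*}|P|+\bigl(\loss^{i^*}_j(P)-u_{i^*}|P|\bigr)_+ .
\]
Summing over the stages and rounds, and applying \eqref{eq:leaf} and Lemma~\ref{lem:cascade}, we obtain
\[
\E\sum_{j=0}^{J-1}\sum_{Q\in\mathcal C}F_j(Q)\le\sum_{\text{leaves }Q}d(Q)+2HJu_{i^*}L+4\rho HL.
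\]
We have $u_{i^*}\le17/\log^2n$ by the choice of $i^*$, and $H\le\log n\le J/\gamma$. So Lemma~\ref{lem:rough} gives
\begin{equation}\label{eq:average}
\frac1J\,\E\sum_{j=0}^{J-1}\sum_{Q\in\mathcal C}F_j(Q)\le\Bigl(\frac{180M^{130}\log(1/\lambda)}{J}+\frac{4\rho}\gamma+o(1)\Bigr)L.
\end{equation}

It remains to handle the edges leaving the root. Since $[R_0]_{50D}=R_0$, the call $\Solve(R_0,h_0,j)$ runs $\Learn_0(R_0,h_0,j)$. For $Q\in\mathcal C$, the edge from the root to $Q$ has length $r(Q)\ge D$. Put $s_Q=60\,r(Q)$ and $S_Q=[\bx(Q)]_{R_0,s_Q}$. Each side moves by less than $2^{-48D}$ times the extent of $\bx(Q)$. So $S_Q$ is admissible for $Q$, and $\miss_Q(S_Q)\le2M^{-16}|Q|$.

The task $(S_Q,h(Q))$ lies in $\Sub_{s_Q}$, and $j-3s_Q=j-d(Q)$. Using only the stale answers to these tasks, we get
\[
|\Solve(R_0,h_0,j)|\ge L'-8M^{-16}L-\sum_{Q\in\mathcal C}F_j(Q).
\]
The left side is nondecreasing in $j$, so its value at $J$ is at least its average over $0\le j<J$. Combine this with \eqref{eq:average} and $L'\ge(1-\eps/10)L$. The lemma follows because, by \eqref{eq:param}, $\eps/10+8M^{-16}+4\rho/\gamma+o(1)\le\eps/4$ for large $n$.
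\end{proof}

\appendix
\section{Probabilistic and Combinatorial Tools}\label{sec:tools}

\begin{fact}[Chernoff bound]\label{fact:chernoff}
Let $Y$ be a sum of independent random variables in $[0,1]$ with $\E Y\le m$. For $0<\sigma\le1$, we have $\Pr[\,|Y-\E Y|\ge\sigma m\,]\le2\exp(-\sigma^2m/3)$.
\end{fact}

The next fact is the classical one-sided maximal inequality.

\begin{fact}\label{fact:maximal}
Let $\kappa_0,\dots,\kappa_E\ge0$. Call an index $e$ \emph{heavy} if $\kappa_{e-k+1}+\dots+\kappa_e>k$ for some $1\le k\le e+1$. Then at most $\sum_e\kappa_e$ indices are heavy.
\end{fact}

\begin{proof}
Take the largest heavy index and a window $\{e-k+1,\dots,e\}$ that shows it to be heavy. Repeat with the largest heavy index below this window. The resulting windows are disjoint and cover all heavy indices, and the size of each window is less than its sum.
\end{proof}

\begin{fact}[short solutions; \cite{hir77}, see also the appendix of \cite{rsss21}]\label{fact:short}
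Given strings $A,B$ of length $n$ and an integer $q\ge1$, a common subsequence of length $\min\{q,\lcs(A,B)\}$ can be found deterministically in time $\widetilde O(nq)$.
\end{fact}

\end{document}
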